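\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathbf{T}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Exactness and polynomial mixing of the L\'evy transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The L\'evy transformation maps a Brownian path $B$ to $\int\sgn(B)\,dB$ and preserves the Wiener measure. We prove that it is exact: the sigma-algebras generated by its iterates decrease to the trivial one. In particular it is ergodic, which answers a long-standing question. The result is quantitative. For a Lipschitz Wiener functional, the conditional expectation given the $n$th iterate converges to the mean at a polynomial rate, and no faster type of decay holds uniformly on this class.

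The proof rests on a rigidity property of the last zeros of the iterates. It lets us describe their successive records by short words, and shows that the first $n$ iterates produce only $O(\log n)$ records. A reflection argument then cancels the Clark--Ocone integrand of the projected functional.
\end{abstract}

\maketitle

\section{Introduction}

One way to study a Wiener functional is to project it on a monotone family of subfiltrations of the Brownian filtration and to follow its martingale representation along the family. Le\~ao and Ohashi \cite{LO} do this for the increasing filtrations generated by the random walks embedded in a Brownian motion $B$. They show that all the information is recovered in the limit, together with the Clark--Ocone integrand.

This paper treats the corresponding question for a classical decreasing family. The martingale part of $|B|$,
\[
(\T B)_t:=\int_0^t\sgn(B_s)\,dB_s,
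\]
is again a Brownian motion, so the \emph{L\'evy transformation} $\T$ preserves the Wiener measure. Each application of $\T$ erases the signs of the excursions, and the filtrations $\mathbb F^n$ of the iterates $B^n:=\T^nB$ decrease. The problem is to decide whether any information survives, that is, whether
\begin{equation}\label{problem}
\E[F\mid\F^n_\infty]\longrightarrow\E F\qquad\text{for every }F\in L^2(\PP).
\end{equation}
Property \eqref{problem} is called \emph{exactness}. It implies mixing of all orders, and hence ergodicity.

The ergodicity of $\T$ is recorded as an open question by Revuz and Yor \cite{RY}, and to our knowledge it has remained unsettled. Dubins and Smorodinsky \cite{DS} proved that a random walk analogue of $\T$ is Bernoulli. This does not transfer to Brownian motion through approximation theorems such as those of \cite{LO}, which concern a fixed functional and give no uniformity in the number of iterations. Dubins, \'Emery and Yor \cite{DEY} related ergodicity to a characterization of Ocone martingales. Malric proved that the zeros of the iterates are dense in $\mathbb R_+$ \cite{M1} and that almost every orbit is dense in Wiener space \cite{M2}; see also Brossard and Leuridan \cite{BL}.

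The work closest to ours is that of Prokaj \cite{P}. He reflects the path at a stopping time where one iterate vanishes and all the earlier ones are far from zero. In this way he reduces strong mixing to conditions on the small values of the stationary sequence $(|B^k_1|)_{k\ge0}$, for instance that its successive minima infinitely often drop by a definite factor. The difficulty is to exclude that these minima approach zero by tiny relative steps. Stationarity alone does not forbid this, and no decorrelation estimate is available beforehand.

We prove \eqref{problem}, with a rate. There are absolute constants $\alpha,C>0$ such that every functional $F$ of $(B_t)_{t\le1}$ which is $1$-Lipschitz for the uniform norm satisfies
\begin{equation}\label{rate}
\Var\bigl(\E[F\mid\F^n_\infty]\bigr)\le Cn^{-\alpha},\qquad n\ge1.
\end{equation}
This is Theorem \ref{main}. The reflection, and its link with gaps between successive minima, are Prokaj's ideas. Our contribution is the proof that such gaps exist at a positive proportion of the scales.

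The argument concerns the last zero $g_k$ of $B^k$ before time $1$. We first show that $\max_{k<n}g_k$ always belongs to a sparse set of times which can be read from $B^n$ alone. The records of $(g_k)_{k<n}$ can therefore be described by a word, and for a given word the records are predictable when the index $k$ runs \emph{downward}. In that direction each step supplies independent excursion signs. Counting words shows that there are only $O(\log n)$ records. On the other hand, the absence of a gap at a given scale creates many records at that scale, with probability bounded below. Gaps must therefore be frequent.

Section \ref{prelim} contains the notation and the rigidity property. In Section \ref{records} we count the records, and in Section \ref{isolated} we obtain the gaps. Section \ref{derivative} applies them to the stochastic derivative and proves \eqref{problem} and \eqref{rate}.

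\section{Preliminaries}\label{prelim}

Let $B$ be the canonical process on Wiener space, with law $\PP$ and augmented filtration $\mathbb F=(\F_t)$. We write $\mathbb F^k=(\F^k_t)$ for the augmented filtration of $B^k=\T^kB$, and $L^k$ for the local time of $B^k$ at zero. The oscillation of a path $w$ on an interval $I$ is $\osc_Iw$. The letters $c$ and $C$ denote positive constants which may change from line to line. Each $B^n$ is an $\mathbb F$-Brownian motion, since
\[
B^n=\int h^n\,dB,\qquad h^n_t:=\prod_{k<n}\sgn(B^k_t).
\]

We use the following classical facts (see \cite{RY}).
\begin{itemize}
\item[(F1)] $B^{k+1}=|B^k|-L^k$ and $L^k_t=-\min_{[0,t]}B^{k+1}$. Thus $|B^k|$ and $B^{k+1}$ determine each other on every interval $[0,t]$.
\item[(F2)] Given $\F^{k+1}_\infty$, the signs of the excursions of $B^k$ are independent and symmetric. In particular, the variables $\sgn(B^k_1)$, $k\ge0$, are i.i.d.
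\item[(F3)] Almost surely, the local extrema of a Brownian path $w$ have distinct nonzero values. Moreover, $w$ takes both signs near $0$, and $w-w_1$ takes both signs on each $[u,1]$, $u<1$.
\end{itemize}
We discard the null set on which (F1) or (F3) fails for some iterate.

Let $g_k\in(0,1)$ be the last zero of $B^k$ before time $1$, and put
\[
G_{a,b}:=\max_{a\le k<b}g_k,\qquad G_n:=G_{0,n}.
\]
By (F1),
\begin{equation}\label{argmin}
g_k\text{ is the location of the minimum of }B^{k+1}\text{ on }[0,1].
\end{equation}
To compare the iterates near time $1$, we set
\[
x_k:=|B^k_1|,\qquad\varepsilon_k:=h^{k+1}_1,\qquad R^k_t:=h^k_1(B^k_1-B^k_t),\quad 0\le t\le1.
\]
Then
\begin{equation}\label{Rformula}
\varepsilon_kR^k_t=x_k-\sgn(B^k_1)B^k_t,\qquad
\varepsilon_kR^{k+1}_t=x_k-|B^k_t|-(L^k_1-L^k_t).
\end{equation}
It follows that
\begin{equation}\label{monotone}
\varepsilon_kR^{k+1}\le\varepsilon_kR^k\quad\text{on }[0,1],
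\end{equation}
with equality on $[g_k,1]$. Consequently,
\begin{equation}\label{agree}
R^a=R^{a+1}=\dots=R^b\quad\text{on }[G_{a,b},1].
\end{equation}

\subsection{Turning times}

\begin{definition}
Let $w$ satisfy (F3). Put $\gamma_0(w)=0$. For $i\ge1$, let $\gamma_i(w)$ be the location of the minimum ($i$ odd) or the maximum ($i$ even) of $w$ on $[\gamma_{i-1}(w),1]$. The elements of $\Gamma(w):=\{\gamma_i(w):i\ge1\}$ are the \emph{turning times} of $w$.
\end{definition}

For $i\ge1$, the two extrema of $w$ on $[\gamma_i,1]$ are attained exactly at $\gamma_i$ and $\gamma_{i+1}$. The turning times increase strictly, and their limit is $1$, because $w$ is constant between that limit and $1$. The next lemma is the rigidity property mentioned in the introduction.

\begin{lemma}\label{rigid}
For all $0\le a<b$, the following hold.
\begin{itemize}
\item[(i)] $G_{a,b}\in\Gamma(B^b)$.
\item[(ii)] Exactly one $k\in[a,b)$ satisfies $g_k=G_{a,b}$.
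\item[(iii)] Every turning time of $B^b$ larger than $G_{a,b}$ is a turning time of $B^a$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use downward induction on $a$. By \eqref{argmin}, $g_{b-1}=\gamma_1(B^b)$. Suppose that $G_{a,b}=\gamma_i(B^b)$ and $g_{a-1}>G_{a,b}$. By \eqref{argmin} and \eqref{agree}, $g_{a-1}$ is the location of an extremum of $B^b$ on $[\gamma_i(B^b),1]$. It is not the left endpoint, so it equals $\gamma_{i+1}(B^b)$.

(ii) Suppose that $j<k$ are two consecutive maximizing indices. The indices between them have smaller last zeros, so $R^{j+1}=R^k$ in a neighborhood of $g_j=g_k$. By \eqref{argmin}, $B^k$ then has a local extremum at its zero $g_k$. This contradicts (F3).

(iii) Let $\gamma_i(B^b)\ge G_{a,b}$. The first turning time of $B^a$ larger than $\gamma_i(B^b)$ is the location of an extremum of $B^a$ on an interval containing $[\gamma_i(B^b),1]$. By \eqref{agree}, it equals $\gamma_{i+1}(B^b)$. Together with (i), this proves the claim.
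\end{proof}

For $\ell\ge1$, let $\Omega_\ell$ be the event that $\osc_{[0,1]}B\le e^\ell$ and that both $B-B_1$ and $B_1-B$ reach the value $e^{-\ell}$ on $[1-e^{-\ell},1]$. The reflection principle gives $\PP(\Omega_\ell^c)\le Ce^{-\ell/2}$.

\begin{lemma}\label{sparse}
For $\ell\ge1$, the probability that $B$ has more than $23\ell$ turning times in $[0,1-e^{-\ell}]$ is at most $Ce^{-\ell/2}$.
\end{lemma}

\begin{proof}
Extend $\hat B_u:=B_1-B_{1-u}$ to a Brownian motion on $\mathbb R_+$. Let $\sigma_0$ be the first time $u\ge e^{-\ell}$ at which $\hat B$ equals its running maximum. Let $\sigma_1$ be the next time it equals its running minimum, and continue alternately. By the strong Markov property, the events that the length of the range at least doubles between $\sigma_i$ and $\sigma_{i+1}$ are independent and have probability $1/2$.At the times $1-\gamma_i(B)$, the process $\hat B$ is alternately at its running maximum and at its running minimum. If more than $23\ell$ of them lie in $[e^{-\ell},1]$, then $\sigma_r\le1$ for $r=\lceil20\ell\rceil$. On $\Omega_\ell$, at most $\log_2(e^{2\ell})\le3\ell$ doublings occur between times $e^{-\ell}$ and $1$. By Hoeffding's inequality, the probability of at most $3\ell$ successes in $r$ fair trials is at most $e^{-4\ell}$.
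\end{proof}

\section{Records of the last zeros}\label{records}

\begin{definition}
An index $\nu\ge0$ is a \emph{record} if $g_\nu>g_k$ for every $k<\nu$. We denote by $N_n$ the number of records smaller than $n$.
\end{definition}

By \eqref{Rformula} and \eqref{agree}, every record satisfies
\begin{equation}\label{xrecord}
x_\nu=\max_{t\in[g_\nu,1]}\varepsilon_\nu(B_1-B_t).
\end{equation}
The aim of this section is to show that $N_n=O(\log n)$ and that $1-G_n$ decays polynomially.

\subsection{Rebounds}

Let $\theta_k$ be the last time before $g_k$ at which $|B^k|=x_k$, when there is such a time.

\begin{definition}
The index $k$ is a \emph{rebound} if $\theta_k$ exists and $B^k_{\theta_k}=B^k_1$.
\end{definition}

The time $\theta_k$ is determined by $|B^k|$, and it does not belong to the excursion straddling time $1$. Hence (F2) gives
\begin{equation}\label{fair}
\PP(k\text{ is a rebound}\mid\F^{k+1}_\infty)\le\tfrac12.
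\end{equation}
Records which are not rebounds are necessarily few.

\begin{lemma}\label{nonrebound}
Let $\ell\ge1$. Outside an event of probability at most $Ce^{-\ell/2}$, at most $10\ell$ records $\nu$ with $g_\nu\le1-e^{-\ell}$ fail to be rebounds.
\end{lemma}

\begin{proof}
Let $\kappa$ be the first $k\ge1$ with $B^k_1<0$. Then $\varepsilon_\kappa=-\varepsilon_{\kappa-1}$, and $\PP(\kappa>\ell)\le2e^{-\ell/2}$ by (F2). Fix a record $\nu>\kappa$.

We first check that $\theta_\nu$ exists. Let $j$ be the largest index below $\nu$ with $\varepsilon_j=-\varepsilon_\nu$. Applying \eqref{monotone} for $j<k<\nu$, and then \eqref{Rformula}, we get
\[
\varepsilon_\nu R^\nu_{g_j}\le\varepsilon_\nu R^{j+1}_{g_j}=-x_j<0.
\]
Thus $|B^\nu_{g_j}|>x_\nu$. Since $g_j<g_\nu$, the time $\theta:=\theta_\nu$ exists.

Now suppose that $\nu$ is not a rebound. Then $B^\nu_\theta=-B^\nu_1$, and on $(\theta,g_\nu)$ the values of $B^\nu$ lie strictly between $B^\nu_\theta$ and $B^\nu_1$. There is no turning time of $B^\nu$ in $(\theta,g_\nu)$, since the first one would be the location of an extremum on an interval containing both $\theta$ and $1$. But $G_\nu<g_\nu$, and $G_\nu\in\Gamma(B^\nu)$ by Lemma \ref{rigid}. Therefore $G_\nu\le\theta$. For every $k<\nu$ with $\varepsilon_k=\varepsilon_\nu$, relations \eqref{Rformula} and \eqref{agree} now yield
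\begin{equation}\label{halving}
x_k\ge x_k-|B^k_\theta|=\varepsilon_kR^k_\theta=\varepsilon_\nu R^\nu_\theta=2x_\nu.
\end{equation}

On $\Omega_\ell$, formula \eqref{xrecord} shows that $x_\nu\in[e^{-\ell},e^\ell]$ for all the records under consideration. By \eqref{halving}, each value of $\varepsilon_\nu$ accounts for at most $1+3\ell$ records $\nu>\kappa$ which are not rebounds. On $\Omega_\ell\cap\{\kappa\le\ell\}$, the total is at most $\ell+1+2(1+3\ell)\le10\ell$.
\end{proof}

\subsection{Addresses}

We cannot apply \eqref{fair} directly to the records, because being a record depends on the earlier iterates. We get around this by listing in advance all the ways in which the records can be found.

A \emph{word} is a finite sequence $d=(d_1,\dots,d_m)$ of positive integers. Its length is $m$ and its size is $|d|:=d_1+\dots+d_m$. Given $n$, a word selects indices $n=\nu_0>\nu_1>\dots>\nu_m$ and times $u_1>\dots>u_m$ by the following rules.
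\begin{itemize}
\item The first time is $u_1=\gamma_{d_1}(B^n)$.
\item For $i\ge2$, the time $u_i$ is the $d_i$th largest turning time of $B^{\nu_{i-1}}$ in $(0,u_{i-1})$.
\item For $i\ge1$, the index $\nu_i$ is the largest $k<\nu_{i-1}$ such that $g_k=u_i$.
\end{itemize}
The procedure stops if a required object does not exist. We say that $d$ \emph{selects} the indices $\nu_i$, $i\ge1$, which have been found.

\begin{lemma}\label{oneword}
Fix $n$ and a word $d$ of length $m$. The probability that $d$ selects $m$ indices, of which at least $9m/10$ are rebounds, is at most $(3/4)^m$.
\end{lemma}

\begin{proof}
Let $I_k$ indicate that $k$ is selected, and let $\xi_k$ indicate that $k$ is a rebound. The value of $I_k$ depends only on $g_i$, $i\ge k$, and on $B^i$, $i>k$. By \eqref{argmin}, it is $\F^{k+1}_\infty$-measurable. Also, $\xi_k$ is $\F^k_\infty$-measurable. Conditioning successively on $\F^1_\infty,\F^2_\infty,\dots$ and using \eqref{fair}, we obtain
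\[
\E\prod_{k<n}\bigl(3^{\xi_k}/2\bigr)^{I_k}\le1.
\]
The probability in question is therefore at most $(2\cdot3^{-9/10})^m\le(3/4)^m$.
\end{proof}

\begin{lemma}\label{address}
For each $n\ge1$ there is a random word $\mathbf a_n$, of length $N_n$, which selects exactly the records smaller than $n$. It satisfies
\begin{equation}\label{size}
|\mathbf a_n|-N_n\le\#\bigl(\Gamma(B^n)\cap[0,G_n]\bigr)+\#\bigl(\Gamma(B)\cap[0,G_n]\bigr).
\end{equation}
\end{lemma}

\begin{proof}
List these records as $\nu_1>\dots>\nu_m=0$, and put $\nu_0=n$ and $u_i=g_{\nu_i}$. The times $u_i$ decrease strictly, and $u_i=G_{\nu_{i-1}}$. By Lemma \ref{rigid}(i) and (ii), $u_i$ is a turning time of $B^{\nu_{i-1}}$, and $\nu_i$ is the only index $k<\nu_{i-1}$ with $g_k=u_i$. This determines the entries $d_i$ of the required word.

The first term on the right of \eqref{size} equals $d_1$. For $i\ge2$, the path $B^{\nu_{i-1}}$ has $d_i-1$ turning times in $(u_i,u_{i-1})$. By Lemma \ref{rigid}(iii), all of them are turning times of $B$. The intervals $(u_i,u_{i-1})$ are disjoint subsets of $[0,G_n]$, and \eqref{size} follows.
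\end{proof}

We call $\mathbf a_n$ the \emph{address}. The following estimate is the core of the paper. Note that it is uniform in $n$.

\begin{proposition}\label{short}
Let $c_1=2400$. For all $n\ge1$ and $\ell\ge1$,
\[
\PP\bigl(G_n\le1-e^{-\ell},\ |\mathbf a_n|>c_1\ell\bigr)\le Ce^{-\ell/2}.
\]
\end{proposition}

\begin{proof}
Remove the exceptional event of Lemma \ref{nonrebound}, and those of Lemma \ref{sparse} for the Brownian motions $B$ and $B^n$. On what remains of the event in the statement, \eqref{size} gives $|\mathbf a_n|-N_n\le46\ell$. Hence $m:=N_n>2300\ell$ and $|\mathbf a_n|-m\le m/50$. Moreover, at most $10\ell\le m/10$ of the selected indices are not rebounds.

The number of words of length $m$ with $|d|-m\le m/50$ is at most
\[
10^{m/50}\sum_{d_1,\dots,d_m\ge1}10^{-(|d|-m)}=10^{m/50}(10/9)^m\le(6/5)^m.
\]
By Lemma \ref{oneword}, the remaining event has probability at most $\sum_{m>2300\ell}(9/10)^m\le Ce^{-\ell}$.
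\end{proof}

\begin{corollary}\label{count}
Let $\beta=1/c_1$. For $n\ge2$,
\begin{equation}\label{countest}
\PP(N_n>4c_1\log n)\le Cn^{-1},\qquad
\PP(G_n\le1-n^{-\beta})\le Cn^{-\beta/2}.
\end{equation}
Moreover, $\inf_k|B^k_t|=0$ almost surely for each $t>0$.
\end{corollary}

\begin{proof}
The arcsine law gives
\begin{equation}\label{arcsine}
\PP(G_n>1-\eta)\le n\sqrt\eta,\qquad0<\eta<1.
\end{equation}
Since $N_n\le|\mathbf a_n|$, the first estimate follows from \eqref{arcsine} with $\eta=n^{-4}$ and Proposition \ref{short} with $\ell=4\log n$.

For the second estimate, take $\ell=\beta\log n$. We may assume that $n$ is large. For $0\le k<n$, consider the word $\mathbf a_{n-k}\circ\T^k$. When it is run from the index $n$, the last index it selects is $k$. These $n$ words are therefore distinct. The number of words of size at most $c_1\ell$ is less than $2^{c_1\ell}=n^{\log2}\le n/2$, so at least half of our $n$ words have size larger than $c_1\ell$. Since $G_{n-k}\circ\T^k\le G_n$ and $\T$ preserves $\PP$, we obtain
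\[
\frac n2\,\PP(G_n\le1-e^{-\ell})
\le\sum_{k<n}\PP\bigl(G_{n-k}\le1-e^{-\ell},\ |\mathbf a_{n-k}|>c_1\ell\bigr)
\le Cne^{-\ell/2}.
\]
In particular $G_n\uparrow1$ almost surely. The last assertion follows from \eqref{xrecord} and scaling.
\end{proof}

\begin{remark}
The second estimate in \eqref{countest} is a quantitative form of Malric's theorem \cite{M1} on the density of the zeros.
\end{remark}

\section{Isolated levels}\label{isolated}

We now let time run forward. Fix $q\in(0,1/2)$, to be chosen below, and put $t_j:=1-q^j$ for $j\ge1$. We refer to $j$ as a \emph{scale}. Omitting $j$ from the notation, define
\[
W^k_u:=q^{-j/2}h^k_{t_j}\bigl(B^k_{t_j+q^ju}-B^k_{t_j}\bigr),\qquad
z_k:=-q^{-j/2}h^k_{t_j}B^k_{t_j},\qquad W:=W^0.
\]
The \emph{levels} $z_k$ are $\F_{t_j}$-measurable and almost surely nonzero, and $W$ is a Brownian motion independent of $\F_{t_j}$. The zeros of $B^k$ in $[t_j,1]$ correspond to the visits of $W^k$ to $z_k$ during $[0,1]$. Since $h^{k+1}_{t_j}=-\sgn(z_k)$, we have
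\begin{equation}\label{recursion}
dW^{k+1}=\sgn(z_k)\sgn(z_k-W^k)\,dW^k.
\end{equation}
In particular, $W^{k+1}=W^k$ until $W^k$ visits $z_k$.

\begin{definition}
Fix $\delta\in(0,1)$. An index $\nu$ is \emph{isolated} at scale $j$ if $|z_\nu|\le3$ and every $z_k$, $k<\nu$, is at distance more than $\delta$ from the segment joining $0$ and $z_\nu$. We denote by $D_j\in\F_{t_j}$ the event that an isolated index exists.
\end{definition}

\subsection{Scales without an isolated index}

For a Brownian motion $X$ and $z\in\mathbb R$, put $\Phi_zX:=\int\sgn(z-X)\,dX$. For $z>0$, Tanaka's formula reads
\begin{equation}\label{tanaka}
\Phi_zX=z-|X-z|+L^z(X),
\end{equation}
where $L^z(X)$ is the local time at $z$. If $X$ visits $z$ during $[0,1]$, the maximum of $\Phi_zX$ on $[0,1]$ is thus at least $z$, and it is attained at the last visit.

For $\mathbf y=(y_1,\dots,y_i)$, write $\Phi_{\mathbf y}:=\Phi_{y_i}\circ\dots\circ\Phi_{y_1}$. In this section, $\|w\|:=\max_{[0,1/2]}|w|$ and $M(w):=\max_{[0,1/2]}w$.

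\begin{lemma}\label{continuity}
For every $i$, the field $\mathbf y\in\mathbb R^i\mapsto\Phi_{\mathbf y}W$ has a version which is continuous for $\|\cdot\|$. With these versions, for every $m\ge1$,
\[
\omega_m(\eta,W):=\max_{1\le i\le m}\sup\bigl\{\|\Phi_{\mathbf y}W-W\|:\mathbf y\in[M(W)-\eta,M(W)+1]^i\bigr\}
\]
tends to zero almost surely as $\eta\downarrow0$.
\end{lemma}

\begin{proof}
Let $X,X'$ be Brownian motions in the same filtration, and put $Y=\|X-X'\|+|z-z'|$. Since $\Phi_zX$ and $\Phi_{z'}X'$ will have different integrators, we also keep track of $Q=\langle X-X'\rangle_{1/2}$. The signs of $z-X$ and $z'-X'$ can differ only when $|X-z|\le Y$. The occupation formula therefore gives
\[
\langle\Phi_zX-\Phi_{z'}X'\rangle_{1/2}\le2Q+16\,Y\sup_aL^a_{1/2}(X).
\]
The supremum of the Brownian local times has moments of all orders \cite[Chapter XI]{RY}. By the Burkholder--Davis--Gundy and Cauchy--Schwarz inequalities, for $r\ge2$,
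\[
\bigl\|\langle\Phi_zX-\Phi_{z'}X'\rangle_{1/2}^{1/2}\bigr\|_{L^r}
\le C_r\|Q^{1/2}\|_{L^r}+C_r\bigl(\|Q^{1/2}\|_{L^r}+|z-z'|\bigr)^{1/2}.
\]
Induction on $i$, followed by the Burkholder--Davis--Gundy inequality, yields
\[
\E\|\Phi_{\mathbf y}W-\Phi_{\mathbf y'}W\|^r\le C_{r,i}|\mathbf y-\mathbf y'|^{r2^{-i}},\qquad|\mathbf y-\mathbf y'|\le1.
\]
Kolmogorov's criterion, with $r$ large, gives the continuous version.

Almost surely, $\Phi_{\mathbf y}W=W$ on $[0,1/2]$ for every rational $\mathbf y$ whose coordinates exceed $M(W)$. By continuity, this holds on $[M(W),M(W)+1]^i$. Uniform continuity on compact sets completes the proof.
\end{proof}

By Corollary \ref{count}, there is a first index $n_*$ with $|z_{n_*}|\le1$. Put $\varsigma:=\sgn(z_{n_*})$. This sign is $\F_{t_j}$-measurable, so $\varsigma W$ is also a Brownian motion independent of $\F_{t_j}$. Given an integer $m\ge1$ with $m\delta<1/2$, let $H_j$ be the event that $w=\varsigma W$ satisfies
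\begin{equation}\label{shape}
\begin{gathered}
2<M(w)<3,\qquad\omega_m(m\delta,w)<\tfrac12,\\
w>-\tfrac12\ \text{on }[0,1],\qquad w<\tfrac12\ \text{on }[\tfrac12,1].
\end{gathered}
\end{equation}

\begin{lemma}\label{many}
Almost surely on $H_j\setminus D_j$, there are at least $m$ records $\nu$ with $g_\nu\in(t_j,t_{j+1})$.
\end{lemma}

\begin{proof}
Equation \eqref{recursion} is unchanged when all the $W^k$ and $z_k$ are multiplied by $\varsigma$, so we may assume that $\varsigma=1$. Write $M=M(W)$. Every negative level with index below $n_*$ is smaller than $-1$.

Call $k\le n_*$ a ladder index if $z_k$ is positive and smaller than all the earlier positive levels. In particular, $n_*$ is a ladder index. A ladder index $k$ with $z_k\le3$ is not isolated, so there is a preceding ladder index, and its level is at most $z_k+\delta$. Let $r_1<r_2<\cdots$ be the ladder indices whose levels are below $M$. Then $z_{r_i}\ge M-i\delta$. Since $M-m\delta>3/2>z_{n_*}$, the indices $r_1,\dots,r_m$ exist and are smaller than $n_*$.

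Let $k_1<k_2<\cdots$ be the indices $k$ for which $W^k$ visits $z_k$ during $[0,1]$, and let $v_i$ be the time of the last such visit for $k_i$. Put $k_0=-1$ and $v_0=0$. We prove by induction that, for $1\le i\le m$,
\begin{equation}\label{induction}
k_i\le r_i,\qquad z_{r_i}\le z_{k_i}\le M+1,\qquad v_{i-1}<v_i<\tfrac12.
\end{equation}

Assume this for the smaller values of $i$. By \eqref{recursion}, all the paths $W^k$ with $k_{i-1}<k\le k_i$ coincide on $[0,1]$ with
\[
X:=\Phi_{(z_{k_1},\dots,z_{k_{i-1}})}W,
\]
where $X=W$ if $i=1$. We may use here the version of Lemma \ref{continuity}, because the levels are independent of $W$ and there are only countably many tuples of indices. Thus $\|X-W\|<1/2$. The difference $X-W$ is constant on $[1/2,1]$: inductively, each of the previous paths stays below $1$ there, and hence below its level. It follows from \eqref{shape} that
\begin{equation}\label{Xshape}
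-1<X<M+1\ \text{on }[0,1],\qquad X<1\ \text{on }[\tfrac12,1].
\end{equation}

We have $\max_{[0,1]}X>z_{r_i}$. For $i=1$ this is the definition of $r_1$, and for $i>1$ it follows from \eqref{tanaka} and $z_{k_{i-1}}\ge z_{r_{i-1}}>z_{r_i}$. As $r_i>k_{i-1}$, we get $k_i\le r_i$. By \eqref{Xshape}, the level $z_{k_i}$ is positive and at most $M+1$. Since $r_i$ is a ladder index, $z_{k_i}\ge z_{r_i}>3/2$. Using \eqref{Xshape} again, we get $0<v_i<1/2$.

Finally, let $i>1$. By \eqref{tanaka}, $X$ attains its maximum at $v_{i-1}$. This maximum is strictly larger than $z_{k_i}$, since $B^{k_i}$ has no local extremum with value zero. As $X_1<z_{k_i}$, the path $X$ visits $z_{k_i}$ after $v_{i-1}$. This proves \eqref{induction}.

We have $g_{k_i}=t_j+q^jv_i$, whereas all the other indices below $k_m$ satisfy $g_k<t_j$. Hence $k_1,\dots,k_m$ are records. Their last zeros precede $t_{j+1}$ because $q<1/2$.
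\end{proof}

\subsection{Frequency of the isolated indices}

We now fix $q$, $m$ and $\delta$, in this order. For large $n$, let
\begin{equation}\label{J}
J=J(n):=\Bigl\lfloor\frac{\beta\log n}{2\log(1/q)}\Bigr\rfloor,
\qquad\text{so that}\quad t_{2J}\le1-n^{-\beta}.
\end{equation}

\begin{proposition}\label{frequent}
There are absolute constants $q\in(0,1/2)$, $\delta\in(0,1)$ and $p,c,C>0$ with the following property. For large $n$, outside an event of probability at most $Cn^{-c}$, we have $G_n>t_{2J}$, and $D_j$ occurs for at least $pJ$ scales $j\in[J,2J)$.
\end{proposition}

\begin{proof}
Let $8p>0$ be the probability that a Brownian path $w$ satisfies $2<M(w)<3$, $w>-1/4$ on $[0,1]$, and $w<1/4$ on $[1/2,1]$. Put $a:=\E\exp(\osc_{[0,1]}B)$, and choose $q$ so small that
\[
b:=\frac{4\sqrt q}{1-\sqrt q}\le\frac{p}{1+\log a}.
\]
By \eqref{J}, there is a constant $c_2$ such that $4c_1\log n\le c_2J$ for large $n$. Choose an integer $m>c_2/p$. By Lemma \ref{continuity}, we can then choose $\delta<1/(2m)$ such that $\PP(\omega_m(m\delta,W)\ge1/2)\le4p$.

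Let $H'_j$ be the event that $w=\varsigma W$ satisfies the first line of \eqref{shape}, that $w>-1/4$ on $[0,1-q]$, and that $w<1/4$ on $[1/2,1-q]$. This event belongs to $\F_{t_{j+1}}$, is independent of $\F_{t_j}$, and has probability at least $4p$. By Hoeffding's inequality, it occurs for at least $3pJ$ scales in $[J,2J)$, except with probability $e^{-2p^2J}$.

If $H'_j$ occurs and $\osc_{[t_{j+1},1]}B<q^{j/2}/4$, then $H_j$ occurs. Let $V$ be the number of scales in $[J,2J)$ for which this oscillation bound fails. The variables $O_i:=q^{-i/2}\osc_{[t_i,t_{i+1}]}B$ are independent, with $\E e^{O_i}\le a$, and
\[
V\le4\sum_{J\le j<2J}\ \sum_{i>j}q^{(i-j)/2}O_i=b\sum_i\pi_iO_i
\]
for deterministic weights satisfying $0\le\pi_i\le1$ and $\sum_i\pi_i=J$. Jensen's inequality gives $\E e^{V/b}\le a^J$, and so $\PP(V>pJ)\le e^{-J}$. Thus, except with probability $Cn^{-c}$, the event $H_j$ occurs for at least $2pJ$ scales in $[J,2J)$.

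By Corollary \ref{count}, we may also assume that $G_n>t_{2J}$ and $N_n\le c_2J$. Every record $\nu$ with $g_\nu<t_{2J}$ is then smaller than $n$. By Lemma \ref{many}, the event $H_j\setminus D_j$ occurs for at most $c_2J/m<pJ$ scales in $[J,2J)$. The proposition follows.
\end{proof}

\section{The stochastic derivative and exactness}\label{derivative}

For $F\in L^2(\F_1)$, let $\mathcal DF$ denote the stochastic derivative, that is, the integrand in
\begin{equation}\label{representation}
F=\E F+\int_0^1\mathcal D_tF\,dB_t=\E F+\int_0^1h^n_t\,\mathcal D_tF\,dB^n_t.
\end{equation}
We show that the sign $h^n_t$ averages out when this representation is projected on $\mathbb F^n$.

\subsection{Reflection at an isolated level}

The next proof uses the reflection of Prokaj \cite{P}. In order to obtain a polynomial bound, we repeat the attempt until it succeeds.

\begin{proposition}\label{parity}
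There are absolute constants $\alpha,C>0$ such that, with $s_n:=1-n^{-\alpha}$,
\[
\E\bigl|\E[h^n_t\mid\F_{s_nt}\vee\F^n_t]\bigr|\le Cn^{-\alpha},\qquad n\ge1,\ t>0.
\]
\end{proposition}

\begin{proof}
By scaling we may take $t=1$, and we may assume that $n$ is large.

\emph{Step 1: one trial.} On $D_j$, let $\nu(j)$ be the least isolated index at scale $j$. Write $z=z_{\nu(j)}$, and let $\rho$ be the hitting time of $z$ by $W$. If $\rho\le1/2$ and $W$ does not visit $-\delta\sgn(z)$ before $\rho$, put
\[
\zeta:=\inf\{u>\rho:|W_u-z|=\delta\}.
\]
Otherwise put $\zeta:=1/2$. We say that the trial at scale $j$ \emph{succeeds} if $\zeta>1$. Its \emph{duration} is the integer
\[
\Delta_j:=\inf\{i\ge1:\zeta\le1-q^i\},
\]
with $\inf\emptyset=\infty$. Almost surely, $\Delta_j$ is finite exactly when the trial fails, and a failure is known at time $t_{j+\Delta_j}$.

Since $|z|\le3$, the conditional probability of success given $\F_{t_j}$ is at least a constant $c>0$. The exit time of a Brownian motion from $(-\delta,\delta)$ has a bounded density, so $\PP(i<\Delta_j<\infty\mid\F_{t_j})\le Cq^i$ for $i\ge1$. Consequently, there is a constant $\lambda>1$ such that
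\begin{equation}\label{lambda}
\E\bigl[\lambda^{\Delta_j}\mathbf 1_{\{\Delta_j<\infty\}}\mid\F_{t_j}\bigr]\le1\quad\text{on }D_j.
\end{equation}

\emph{Step 2: repeated trials.} Launch a trial at the first scale $j\in[J,2J)$ for which $D_j$ occurs. If it fails, launch the next one at the first $j'\in[j+\Delta_j,2J)$ for which $D_{j'}$ occurs, and continue in this way. The event $\Lambda_j$ that a trial is launched at scale $j$ belongs to $\F_{t_j}$.

By \eqref{lambda} and successive conditioning, the product of the variables $\lambda^{\Delta_j}\mathbf 1_{\{\Delta_j<\infty\}}$ over the launched trials has expectation at most $1$. If all these trials fail, the sum of their durations is at least the number of scales $j\in[J,2J)$ for which $D_j$ occurs. The probability that this number is at least $pJ$ and all the trials fail is thus at most $\lambda^{-pJ}$.

If the trial at scale $j$ succeeds, then $W$ stays within $\delta$ of the segment joining $0$ and $z$ throughout $[0,1]$. By isolation and \eqref{recursion},
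\begin{equation}\label{success}
\begin{gathered}
W^k=W\ \text{on }[0,1]\quad\text{for }k\le\nu(j),\\
B^k\text{ has no zero in }[t_j,1]\quad\text{for }k<\nu(j).
\end{gathered}
\end{equation}
If in addition $G_n>t_{2J}$, this forces $\nu(j)<n$. The events
\[
A_j:=\Lambda_j\cap\{\nu(j)<n\}\cap\{\text{the trial at scale $j$ succeeds}\},\qquad J\le j<2J,
\]
are disjoint. By Proposition \ref{frequent}, their union $A$ satisfies $\PP(A^c)\le Cn^{-c}$.

\emph{Step 3: reflection.} Fix $j$. Let $\tau$ be the stopping time equal to $t_j+q^j\rho$ on $D_j$ and to $\infty$ elsewhere. Let $\tilde B$ be the Brownian motion obtained by reflecting $B$ after $\tau$, and mark with a tilde the objects built from $\tilde B$. Reflection preserves the path up to $\tau$, and it preserves $|W-z|$. Hence $\tilde A_j=A_j$.

On this event, write $\nu=\nu(j)$. Property \eqref{success} holds for both $B$ and $\tilde B$. Therefore $\sgn(\tilde B^k_1)=\sgn(B^k_1)$ for $k<\nu$, while
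\[
\tilde B^\nu=B^\nu\ \text{on }[0,\tau],\qquad\tilde B^\nu=-B^\nu\ \text{on }[\tau,1].
\]
By (F1), $\tilde B^k=B^k$ on $[0,1]$ for all $k>\nu$. Since $\nu<n$, we get $\tilde h^n_1=-h^n_1$, whereas the restrictions of $B$ to $[0,t_J]$ and of $B^n$ to $[0,1]$ are unchanged. It follows that $\E[Yh^n_1\mathbf 1_{A_j}]=0$ for every bounded variable $Y$ which is measurable with respect to $\F_{t_J}\vee\F^n_1$. Summing over $j$, we obtain
\[
\E\bigl|\E[h^n_1\mid\F_{t_J}\vee\F^n_1]\bigr|\le\PP(A^c)\le Cn^{-c}.
\]
Take $0<\alpha<\min(c,\beta/2)$. Then $s_n\le t_J$ for large $n$, and the result follows.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
There are absolute constants $\alpha,C>0$ with the following property. If $T>0$ and $F$ is a functional of $(B_t)_{t\le T}$ which is $K$-Lipschitz for the uniform norm, then
\begin{equation}\label{mainest}
\Var\bigl(\E[F\mid\F^n_\infty]\bigr)\le CK^2T\,n^{-\alpha},\qquad n\ge1.
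\end{equation}
Moreover, $\bigcap_n\F^n_\infty$ is trivial. In other words, the L\'evy transformation is exact.
\end{theorem}

\begin{proof}
By scaling, assume that $K=T=1$. We may also assume that $n\ge2$. By polygonal interpolation and mollification, $F$ is an $L^2$-limit of functionals $f(B_{u_1},\dots,B_{u_N})$ with $f$ smooth and $\sum_i|\partial_if|\le1$. It suffices to treat these. For them, the Clark--Ocone formula gives
\[
Z_t:=\mathcal D_tF=\E[U_t\mid\F_t],\qquad
U_t:=\sum_i\partial_if(B_{u_1},\dots,B_{u_N})\mathbf 1_{\{t\le u_i\}}.
\]
In particular $|Z_t|\le1$.

Write $\E[F\mid\F^n_\infty]-\E F=\int_0^\infty Y_t\,dB^n_t$, where $Y$ is $\mathbb F^n$-predictable. By \eqref{representation},
\[
\E\int_0^\infty Y_t^2\,dt=\E\int_0^1Y_t\,h^n_tZ_t\,dt.
\]
The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{projection}
\Var\bigl(\E[F\mid\F^n_\infty]\bigr)\le\int_0^1\E\bigl|\E[h^n_tZ_t\mid\F^n_t]\bigr|^2dt.
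\end{equation}
Put $s=s_n$ and $\bar Z_t:=\E[U_t\mid\F_{st}]$. Since $|\bar Z_t|\le1$, conditioning first on $\F_{st}\vee\F^n_t$ and applying Proposition \ref{parity} gives
\begin{equation}\label{past}
\E\bigl|\E[h^n_t\bar Z_t\mid\F^n_t]\bigr|^2\le Cn^{-\alpha}.
\end{equation}

It remains to compare $Z$ and $\bar Z$. With $\psi(t):=\E Z_t^2\in[0,1]$, we have
\[
\E|Z_t-\bar Z_t|^2=\psi(t)-\E\bar Z_t^2\le\psi(t)-\psi(st)+2\,\E|U_t-U_{st}|.
\]
Now $\int_0^1(\psi(t)-\psi(st))\,dt\le\int_s^1\psi(t)\,dt\le1-s$. Also, each set $\{t\le1:st\le u_i<t\}$ has length at most $1-s$. Hence
\[
\int_0^1\E|Z_t-\bar Z_t|^2\,dt\le3(1-s)=3n^{-\alpha}.
\]
Together with \eqref{projection} and \eqref{past}, this proves \eqref{mainest}.

Lipschitz functionals with finite horizon are dense in $L^2(\PP)$, and conditional expectations are contractions. Thus \eqref{problem} holds in $L^2$ for every $F\in L^2(\PP)$. Applying it to the indicator of an event in $\bigcap_n\F^n_\infty$ shows that this event is trivial.
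\end{proof}

\begin{remark}
The power law in \eqref{mainest} cannot be replaced by a faster type of decay. Take $\eta=a/n^2$, with $0<a<1$, and $F=|B_1-B_{1-\eta}|$. This functional is $2$-Lipschitz and has variance $(1-2/\pi)\eta$. By \eqref{agree} and \eqref{arcsine}, $F=F\circ\T^n$ outside an event of probability at most $\sqrt a$. Hence $\E|F-F\circ\T^n|^2\le Ca^{1/4}\eta$. For a small fixed $a$,
\[
\Var\bigl(\E[F\mid\F^n_\infty]\bigr)\ge\Var F-\E|F-F\circ\T^n|^2\ge cn^{-2}.
\]
The best exponent therefore lies in $(0,2]$. The value given by our proof is very small, and we have not tried to optimize it.
\end{remark}

\subsection{Consequences}

\begin{corollary}\label{ergodic}
The L\'evy transformation is mixing of all orders, and in particular ergodic. For every $F\in L^1(\PP)$,
\[
\frac1n\sum_{k<n}F(\T^kB)\longrightarrow\E F\qquad\text{almost surely}.
\]
If $F$ is as in Theorem \ref{main} and $Y\in L^2(\PP)$, then
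\[
|\operatorname{Cov}(F,Y\circ\T^n)|\le CK\sqrt T\,\|Y\|_{L^2}\,n^{-\alpha/2}.
\]
\end{corollary}

\begin{proof}
For all $F,Y\in L^2(\PP)$, we have
\[
|\operatorname{Cov}(F,Y\circ\T^n)|\le\|\E[F\mid\F^n_\infty]-\E F\|_{L^2}\,\|Y\|_{L^2}.
\]
This gives the covariance estimate. It also gives mixing uniformly over $\|Y\|_{L^2}\le1$, and mixing of all orders follows by induction on the number of factors. The almost sure limit is Birkhoff's theorem.
\end{proof}

Thus almost every orbit is equidistributed with respect to the Wiener measure, which strengthens the density theorem of \cite{M2,BL}. Our last statement is the characterization of Ocone martingales that Dubins, \'Emery and Yor \cite{DEY} reduced to the ergodicity of $\T$.

\begin{corollary}
Let $X$ be a continuous local martingale with $X_0=0$ and $\langle X\rangle_\infty=\infty$, and write $X=W_{\langle X\rangle}$ with $W$ a Brownian motion. If $\int\sgn(X)\,dX$ has the same law as $X$, then $W$ and $\langle X\rangle$ are independent.
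\end{corollary}

\begin{proof}
We have $\int\sgn(X)\,dX=(\T W)_{\langle X\rangle}$. The hypothesis therefore shows that $(\T^nW,\langle X\rangle)$ has the same law as $(W,\langle X\rangle)$ for every $n$. For bounded measurable $F$ and $Y$, mixing gives
\[
\E[F(W)Y(\langle X\rangle)]
=\E\bigl[F(\T^nW)\,\E[Y(\langle X\rangle)\mid W]\bigr]
\longrightarrow\E F(W)\,\E Y(\langle X\rangle).\qedhere
\]
\end{proof}

\end{document}
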